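\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[theo]{Example}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\AI}{\operatorname{AInn}}
\newcommand{\TI}{\operatorname{TInn}}
\newcommand{\Ap}{\overline{\operatorname{Inn}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\Ka}{\overline{K}{}_1^{\rm alg}}
\newcommand{\uK}{\underline{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
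\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\numberwithin{equation}{section}

\title{The normal subgroups of the outer automorphism group\\ of a simple $C^*$-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $A$ be an infinite-dimensional unital separable simple $C^*$-algebra. We show that if $A$ is exact, then $\Out(A)$ has a least non-trivial normal subgroup. This subgroup is simple and comes from asymptotically inner automorphisms. When $A$ has a tracial state, the existence of a least non-trivial normal subgroup is equivalent to exactness. For a Kirchberg algebra the subgroup is all of $\AI(A)/\Inn(A)$. For a finite classifiable algebra it is the kernel of a surjection
$$\AI(A)/\Inn(A)\longrightarrow \Out_T(M)$$
onto the trace-preserving outer automorphism group of the uniform tracial completion $M$. When there are finitely many extremal traces we obtain all normal subgroups of $\Out(A)$ from those of $\Aut(A)/\AI(A)$.
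\end{abstract}

\section{Introduction}

For a unital $C^*$-algebra $A$ let $\Inn(A)\subset\Aut(A)$ be the group of automorphisms $\Ad u$, $u\in U(A)$, and put $\Out(A)=\Aut(A)/\Inn(A)$. An automorphism is approximately inner if it is a pointwise limit of inner ones. It is asymptotically inner if the limit can be taken along a norm continuous path of unitaries. This gives normal subgroups
$$\Inn(A)\subset\AI(A)\subset\Ap(A)\subset\Aut(A).$$
Throughout the paper $A$ is {\em infinite-dimensional, unital, separable and simple}.

For an AT algebra of real rank zero the top quotient is given by K-theory \cite{ER}, and Kishimoto and Kumjian \cite{KK} found an isomorphism
$$\tilde\eta:\Ap(A)/\AI(A)\cong{\rm OrderExt}(K_1(A),K_0(A))\oplus{\rm Ext}(K_0(A),K_1(A)).$$
Their result has been carried over to much larger classes \cite{Li1,GLN}. Our subject is the remaining quotient $\AI(A)/\Inn(A)$, on which all these invariants vanish. To ask whether further homomorphic invariants exist is to ask for the normal subgroups of $\Out(A)$.

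The model answer is Connes' theorem that $\Out(\cR)$ is simple, where $\cR$ is the hyperfinite II$_1$ factor \cite{Co1}. The corresponding work on $C^*$-algebras has mostly concerned {\em closed} normal subgroups. Elliott and R\o rdam \cite{ER} conjectured that the closure of $\{\Ad u: u\in U_0(A)\}$ is topologically simple. This was proved in special cases in \cite{ER,NRu} and in general by Robert \cite{Ro}; see also \cite{AD}. Such results cannot distinguish between $\Inn(A)$ and $\Ap(A)$. On the algebraic side, Aiello \cite{Ai} showed that $\Inn(\cO_n)$ is the unique minimal normal subgroup of $\Aut(\cO_n)$. It is also known that $\Ap(A)/\Inn(A)$ is always very large \cite{JP,Lu}.

We define a normal subgroup $\TI(A)$ of {\em thin} automorphisms, with
$$\Inn(A)\subset\TI(A)\subset\AI(A).$$
Our first result is that for every exact $A$,
$$\TI(A)/\Inn(A)\ \mbox{ is simple and lies in every non-trivial normal subgroup of }\Out(A).$$
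Neither nuclearity nor any regularity property is assumed. If instead $A$ has a tracial state and is not exact, the non-trivial normal subgroups of $\Out(A)$ have trivial intersection. Thus, in the presence of a trace, the abstract group $\Out(A)$ determines whether $A$ is exact.

Next we identify $\TI(A)$ for the algebras of the classification theorem. For a Kirchberg algebra it is $\AI(A)$. Call $A$ {\em finite classifiable} if it is nuclear and $\cZ$-stable, satisfies the UCT, and has a tracial state. Let $M$ be its uniform tracial completion, and let $\Out_T(M)$ be the group of automorphisms of $M$ fixing every trace of $A$, modulo inner ones. We obtain an exact sequence
$$1\longrightarrow\TI(A)/\Inn(A)\longrightarrow\AI(A)/\Inn(A)\longrightarrow\Out_T(M)\longrightarrow1.$$
If the set $X$ of extremal traces is finite, then
$$\Aut(A)/\TI(A)\cong\Out(\cR)^X\rtimes\bigl(\Aut(A)/\AI(A)\bigr),$$
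and the normal subgroups of $\Out(A)$ can be listed (see Theorem~\ref{main}). It follows that $\tilde\eta$ is the abelianization map of $\Ap(A)/\Inn(A)$, and that the automorphism group of a UHF algebra or of $\cZ$ has exactly four normal subgroups. For infinite $X$ we do not list the normal subgroups of $\Out_T(M)$.

Connes derived his theorem from the classification of automorphisms, and for Kirchberg algebras one could try to do the same with \cite{Na}. No classification is available for a general exact algebra. We use instead fragmentation and displacement, as is done for homeomorphism groups \cite{An}. The infinite products we use go back to \cite{JP}, and the use of two interlaced products to \cite[\S4]{KK}. The construction of central sequences from an irreducible representation is in the spirit of \cite{KOS,AK}. Lemma~\ref{dom} adapts the proof of property (SI) by Matui and Sato \cite{MS}, itself modelled on an argument of Kirchberg.

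Section 2 introduces an ideal of the central sequence algebra and expresses certain of its unitaries through an arbitrary outer automorphism. Section 3 transfers this to $\Out(A)$. Section 4 identifies $\TI(A)$, and Section 5 computes the quotient.

\section{Thin central sequences}

Fix a dense sequence $(a_j)$ in the unit ball of $A$ with $a_1=1$. Put $A_\infty=\ell^\infty(A)/c_0(A)$ and $F=A_\infty\cap A'$. For $x\in A_\infty$ we write $(x_n)$ for a representing sequence, which is taken unitary, positive or contractive if $x$ is. A {\em reindexing} is a map $r:\mathbf N\to\mathbf N$ tending to infinity. The map $x\mapsto x^r=(x_{r(n)})$ is an endomorphism of $A_\infty$ which fixes $A$ and commutes with $\Aut(A)$. We write $(u,v)=uvu^{-1}v^{-1}$. For a $C^*$-subalgebra $B\subset F$, the group generated by the $e^{ih}$ with $h=h^*\in B$ is denoted by $U_0(B)$. Cuntz subequivalence is denoted by $\precsim$.

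We use three standard consequences of our assumptions on $A$. Every non-zero hereditary subalgebra contains a cone over $M_N$ for every $N$. Finitely many non-zero positive elements have a non-zero common lower bound for $\precsim$, inside any given non-zero hereditary subalgebra. Finally, if $e\in F_+$ and $\|e_n\|\to1$, then
\begin{equation}\label{iso}
\|(1\otimes e_n)y\|\to\|y\|,\qquad y\in M_k\otimes A,
\end{equation}
because the natural map $C^*(e^r)\otimes A\to A_\infty$ is injective for every $r$.

A set of sequences in a set $X$ is {\em local} if it equals $\{(x_n):\mu(x_n)\to0\}$ for some function $\mu:X\to[0,\infty)$, called a {\em gauge}. For us $X$ is a countable product of balls of $A$ and copies of $U(A)$. A condition on elements of $A_\infty$ with given norm bounds is local if the set of their representing sequences is local. Membership in $F$ and $*$-algebraic relations are local, and so is a countable conjunction of local conditions. If a condition on $(x,y)$ has gauge $\mu$, then the existence of a suitable $y$ is a local condition on $x$, with gauge $\inf_y\mu(x,y)$. In particular, a relation which can be solved up to an arbitrarily small error, by elements subject to a fixed local condition, can be solved exactly. This is Kirchberg's {\em $\eps$-test}.

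A map $A\to A$ is {\em factorable} if it equals $\psi\sigma$, where $\sigma:A\to M_d$ is unital completely positive (u.c.p.) and $\psi:M_d\to A$ is completely positive. Call $p\in F_+$ {\em thin} if
\begin{itemize}
\item[(T1)] for every non-zero $b\in A_+$ and $\eps>0$, we have $(p_n-\eps)_+\precsim b$ for all large $n$;
\item[(T2)] there are factorable maps $\varphi_n$ with $\|\varphi_n(a)-ap_n\|\to0$ for all $a\in A$.
\end{itemize}
Put $I=\{x\in F: x^*x\mbox{ is thin}\}$.

\begin{lem}\label{ideal}
$I$ is a closed ideal of $F$, and membership in $I$ is local. The ideal $I$ is invariant under reindexings, under $\Aut(A)$, and under $\Ad u$ for every $u\in U(A_\infty)$ with $uAu^*=A$.
\end{lem}
\begin{proof}
The set of thin elements is closed, and is stable under sums and under $p\mapsto c^*pc$ for $c\in F$. For sums in (T1), use two orthogonal non-zero positive elements of $\her(b)$. Any such set is the positive part of a closed ideal.

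In (T1) it suffices to test countably many $b$ and $\eps$. Condition (T2) has the gauge $\inf_\varphi\sum_j2^{-j}\|\varphi(a_j)-a_jp\|$. This gives locality, and hence invariance under reindexings.

Suppose that automorphisms $\alpha_n$ converge to an automorphism $\alpha$ and that $p$ is thin. Then $(\alpha_n(p_n))$ satisfies (T2) with the maps $\alpha_n\varphi_n\alpha_n^{-1}$. It satisfies (T1) since $(\alpha^{-1}(b)-\delta)_+\precsim\alpha_n^{-1}(b)$ for $\delta>0$ and large $n$. This covers the other two assertions.
\end{proof}

If $p$ is thin then so is $p^{1/2}$. Compressing the maps for $p^{1/2}$ by $(p_n-\eta)_+^{1/4}$, we get for each $\eta>0$ factorable maps
\begin{equation}\label{compress}
\varphi_n:A\to\her((p_n-\eta)_+)\quad\mbox{with}\quad\limsup_n\|\varphi_n(a)-ap_n\|\leq\eta\|a\|.
\end{equation}

Fix a pure state $\omega$ of $A$ with GNS representation $\pi$ on $\mathcal H$.

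\begin{lem}\label{exc}
Let $\sigma:A\to M_d$ be u.c.p., $\cF\subset A$ finite, $\eps>0$ and $N\in\mathbf N$. Let $e\in F$ be a positive contraction with $\|e_m\|\to1$. Then for all large $m$ there are rows $Y_1,\dots,Y_N\in M_{1,d}(A)$ and a positive contraction $p\in A$, acting as a unit on some non-zero hereditary subalgebra $D$, such that
$$\|Y_k^*aY_l-\delta_{kl}\,\sigma(a)\otimes p\|<\eps\quad(a\in\cF),\qquad\|e_mY_k-Y_k\|<\eps.$$
\end{lem}
\begin{proof}
By Glimm's lemma and Kadison's transitivity theorem there are $c_1,\dots,c_d\in A$ such that the matrix $(\omega(c_i^*ac_j))$ is within $\eps/2$ of $\sigma(a)$ for $a\in\cF$ (see the proof of \cite[Lemma 3.1]{MS}). Let $\delta>0$. By excision \cite{AAP} there is $h\in A_+$ of norm one with
$$\|hc_i^*ac_jh-\omega(c_i^*ac_j)h^2\|<\delta,\qquad a\in\cF.$$
For large $m$ we have $\|[e_m,c_i]\|<\delta$ and, by (\ref{iso}), $\|he_mh\|>1-\delta^2$. Put $D_0=\her((he_mh-1+\delta^2)_+)\neq0$. A contraction $y\in D_0$ satisfies $y^*(1-he_mh)y\leq\delta^2$, whence $\|hy-y\|\leq\delta$ and $\|e_my-y\|\leq2\delta$.

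A cone over $M_N$ in $D_0$ provides contractions $y_1,\dots,y_N$ with $y_k^*y_l=\delta_{kl}p$, where $p$ acts as a unit on a non-zero hereditary subalgebra. If $\delta$ is small enough, the rows $Y_k=(c_1y_k,\dots,c_dy_k)$ have the required properties.
\end{proof}

\begin{lem}\label{exist}
There is $x\in I$ with $\|x_n\|\to1$ and $x^2=0$. Given an outer automorphism $\gamma$, we can also arrange that $e=x^*x$ satisfies $e\gamma(e)=0$.
\end{lem}
\begin{proof}
Let $\cF=\cF^*\ni1$ be finite and let $b\in A_+$ be non-zero. From a quasicentral approximate unit take a positive finite rank operator $k$ on $\mathcal H$, of norm one, which almost commutes with $\pi(\cF)$. Let $\sigma:A\to M_d$ be the compression of $\pi$ to the span of $\pi(\cF)k\mathcal H$. Then $k\in M_d$, and for $a\in\cF$,
$$k\bigl(\sigma(a^*a)-\sigma(a)^*\sigma(a)\bigr)k=0,\qquad[\sigma(a),k]=[\pi(a),k].$$
Apply Lemma~\ref{exc} with $N=2$, $e_m=1$, the set $\cF\cup\{a^*a:a\in\cF\}$ and a small tolerance. Choose $q\in D_+$ of norm one with $1_d\otimes q\precsim b$, and put
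$$Z_l=Y_l(1\otimes q),\qquad x=Z_1(k\otimes1)Z_2^*.$$
Then $Z_l^*aZ_m\approx\delta_{lm}\sigma(a)\otimes q^2$. Expanding the square of the difference shows that $aZ_lk\approx Z_l\sigma(a)k$ for $a\in\cF$. Hence
$$[a,x]\approx0,\quad x^2\approx0,\quad\|x\|\approx1,\quad x^*ax\approx Z_2(k\sigma(a)k\otimes q^2)Z_2^*,\quad x^*x\precsim b.$$

If $\gamma$ is outer, Kishimoto's lemma \cite[Lemma 1.1]{Ki} says that $\inf\|qc\gamma(q)\|=0$ for every $c\in A$, where $q$ runs over the positive elements of norm one in any non-zero hereditary subalgebra. Apply it in turn to the entries of $Y_2^*\gamma(Y_2)$, shrinking the hereditary subalgebra each time. We can thus choose $q$ so that also $Z_2^*\gamma(Z_2)\approx0$, and then $x\gamma(x^*)\approx0$.

All errors can be made arbitrarily small. Letting $\cF$ grow and $b$ decrease gives the required sequence.
\end{proof}

The next lemma is the only place where exactness is used.

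\begin{lem}\label{dom}
Suppose that $A$ is exact. Let $f\in I$ and $e\in F$ be positive contractions with $\|e_m\|\to1$, and let $B,B'\subset F$ be separable. Then there are a reindexing $r$ and $s_1,s_2,\ldots\in I$ such that
$$s_i^*s_j=\delta_{ij}f,\qquad e^rs_j=s_j,\qquad[(B')^r,B]=0.$$
\end{lem}
\begin{proof}
Fix $K\in\mathbf N$, put $\cF=\{a_1,\dots,a_K\}$, and let $\eta>0$ be small. By exactness $\pi$ is a nuclear map \cite[\S3.9]{BO}. So there are u.c.p.\ maps $\sigma:A\to M_d$ and $\rho:M_d\to B(\mathcal H)$ with $\|\rho\sigma(a)-\pi(a)\|<\eta$ on $\cF$. By Arveson's theorem the maps (\ref{compress}) for $f$ extend to $B(\mathcal H)$, with the same norms and with values in $D_n=\her((f_n-\eta)_+)$. Composing with $\rho$ gives completely positive maps $\psi_n:M_d\to D_n$ such that
$$\|\psi_n\sigma(a)-af_n\|<3\eta,\qquad a\in\cF,$$
for large $n$. Note that $\sigma$ does not depend on $n$. Factoring the positive matrix $(\psi_n(e_{ij}))$, write $\psi_n(y)=\sum_{l=1}^dC_l^*(y\otimes1)C_l$ with columns $C_l\in M_{d,1}(D_n)$.

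Fix a large $m$ and apply Lemma~\ref{exc} with $N=Kd$ and tolerance $\eta/d^2$, indexing the rows as $Y_{jl}$. By (T1), for all large $n$ there is $t\in A$ with $t^*t=(f_n-\eta)_+$ and $tt^*\in D$. Multiply the entries of the $C_l$ on the left by the polar part of $t$. They remain in $A$, the formula for $\psi_n$ is unchanged, and now $(1\otimes p)C_l=C_l$. The elements $s_{j,n}=\sum_lY_{jl}C_l$ satisfy
$$\|s_{i,n}^*as_{j,n}-\delta_{ij}af_n\|<1/K,\qquad\|e_ms_{j,n}-s_{j,n}\|<1/K$$
for $a\in\cF$ and $i,j\leq K$, provided that $\eta$ was small enough.

Choose such integers $m=m_K\to\infty$. Put $r(n)=m_{K(n)}$, where $K(n)\to\infty$ so slowly that the estimates for $K(n)$ hold at $n$, and that $(B')^r$ commutes with $B$. We obtain $s_j\in A_\infty$ with $e^rs_j=s_j$ and $s_i^*as_j=\delta_{ij}af$ for all $a\in A$. The last relation gives $[a,s_j]^*[a,s_j]=0$. So $s_j\in F$, and therefore $s_j\in I$.
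\end{proof}

Let $B\cong B_0\otimes\cK$ be a separable stable subalgebra of $F$. Take an approximate unit $(g_n)$ of $B_0$ with $g_{n+1}g_n=g_n$. We call the algebras $M_n(\her(g_n))$ the {\em corners} of $B$, and write $B^c$ for their union. Every corner has a positive contraction in $B^c$ acting on it as a unit. For positive $f\in B^c$ there are $y_1,y_2,\ldots\in B^c$ and $t_1,t_2\in\mathbf C1+B$ with
\begin{equation}\label{room}
y_i^*y_j=\delta_{ij}f,\quad fy_j=0,\qquad t_1^*t_1+t_2^*t_2=1,\quad ft_j=0.
\end{equation}
Indeed, the $y_j$ come from the matrix units. If $g\in B^c$ is a positive contraction with $fg=f$, take $t_1=(1-g)^{1/2}$ and let $t_2$ be the element $y_1$ for $g$.

We recall from \cite{HR} that a separable $C^*$-algebra is stable if a dense set of its positive elements have the form $s^*s$ with $s^2=0$. It is also stable if some stable subalgebra contains an approximate unit for it.

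\begin{lem}\label{stable}
If $B,B'\subset F$ are commuting separable stable subalgebras, then $E=C^*(B,B')$ is stable.
\end{lem}
\begin{proof}
Let $f\in B^c$ and $f'\in B'^c$ be positive. Choose $y_j$ for $f$, and $y_j',t_j'$ for $f'$, as in (\ref{room}). Choose $t_j$ for a positive contraction in $B^c$ which acts as a unit on $f,y_1,y_2$. Then
$$s=y_1t_1'+y_2t_2'+t_1y_1'+t_2y_2'\in E$$
satisfies $s^*s=f+f'$ and $(f+f')s=0$. If $v$ is the polar part of $s$ and $a\in\her_E(f+f')$ is positive, then $va^{1/2}\in E$ has square zero. Such elements $a$ are dense in $E_+$.
\end{proof}

Let $\cC$ be the union of the groups $U_0(B)$, where $B$ runs over the separable stable subalgebras of $I$, including $0$. Let $H$ be the group generated by $\cC$. Both have the invariance properties in Lemma~\ref{ideal}.

\begin{lem}\label{class}
\begin{enumerate}
\item If $B$ is separable and stable, every $w\in U_0(B)$ is a limit of commutators $(a,e^{ih})$, where $a\in U_0(C)$, $h=h^*\in C$ and $\|h\|\leq\pi$ for some corner $C$.
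\item Membership in $\cC$ is local.
\item Let $\mu:U(A)\to[0,\infty)$ be a gauge for $\cC$. For every $\eps>0$ there is $\delta(\eps)\in(0,\eps]$ with the following property: if $\mu(v)<\delta(\eps)$, there is $\eta>0$ such that $\mu(v')<\eta$ implies $\mu(vv')<\eps$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) This is a familiar device in the study of exponential rank \cite{Ph1}. We may assume that $w\in U_0(C_0)$ for a corner $C_0$. Choose $w=w_0,w_1,\dots,w_N=1$ in $U_0(C_0)$ with consecutive terms close, and put $a={\rm diag}(w_0,\dots,w_N)\in U_0(M_{N+1}(C_0))$. Write the cyclic shift in $M_{N+1}$ as $e^{ik}$ with $\|k\|\leq\pi$. Put $h=k\otimes g$, where $g$ is a positive contraction of the same matrix size as $C_0$ which acts as a unit on it. Then
$$(a,e^{ih})={\rm diag}(w,w_1w_0^*,\dots,w_Nw_{N-1}^*)\approx w.$$

(2) We claim that $w\in\cC$ if and only if there are self-adjoint $h,h'\in I$ of norm at most $\pi$, and $s_1,s_2,\ldots\in F$, such that
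\begin{equation}\label{witness}
w=e^{ih}e^{ih'},\qquad s_i^*s_j=\delta_{ij}(h^2+h'^2),\qquad(h^2+h'^2)s_j=0.
\end{equation}
Necessity follows from (1), (\ref{room}) and the $\eps$-test. Conversely, the elements $h,h',s_j$ generate a copy of $C^*(h,h')\otimes\cK$ inside $I$. The condition just described is local.

(3) If this fails, there are $\eps>0$ and unitaries $v_n$ and $v'_{n,i}$ with
$$\mu(v_n)<1/n,\qquad\mu(v'_{n,i})<1/i,\qquad\mu(v_nv'_{n,i})\geq\eps.$$
Choose solutions of (\ref{witness}) for $v=(v_n)$ and for each of the sequences $(v'_{n,i})_i$. They consist of central sequences. So if $i(n)$ grows fast enough, the $i(n)$-th terms form a solution for $v'=(v'_{n,i(n)})$ which $*$-commutes with the solution for $v$. Thus $v\in U_0(B)$ and $v'\in U_0(B')$ for commuting separable stable $B,B'\subset I$. Lemma~\ref{stable} gives $vv'\in\cC$, a contradiction.
\end{proof}

\begin{prop}\label{word}
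Suppose that $A$ is exact and that $\gamma\in\Aut(A)$ is outer. For every $w\in\cC$ there are $a,b,c\in\cC$ such that
$$w=(a\gamma'(a^*),b),\qquad\mbox{where }\gamma'=\Ad c^*\circ\gamma\circ\Ad c.$$
Moreover $I$ contains a non-zero separable stable subalgebra.
\end{prop}
\begin{proof}
Take $e\in I$ from Lemma~\ref{exist} and apply Lemma~\ref{dom} with $f=e$. The elements $s_is_j^*$ generate a non-zero stable algebra $B'\subset I$ on which $e^r$ acts as a unit. Hence $B'\gamma(B')=0$. Stability and this relation are preserved by reindexing.

By Lemma~\ref{class} and the $\eps$-test, it suffices to treat $w=(a,b)$ with $a,b\in U_0(C)$, where $C$ is a corner of a separable stable $B\subset I$. Let $f\in B^c$ be a positive contraction acting as a unit on $C$, and choose $t_1,t_2$ for $f$ as in (\ref{room}). Choose a positive $e'\in B'^c$ of norm one, and $y_1,y_2\in B'$ with $y_i^*y_j=\delta_{ij}e'$. Passing to a subsequence in $B'$, we may assume that $\|e'_n\|\to1$. By Lemma~\ref{dom}, after a further reindexing of $B'$, the algebras $B$ and $B'$ commute, and there is $s_0\in I$ with $s_0^*s_0=f$ and $e's_0=s_0$. Put
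$$s=(y_1t_1+y_2t_2)s_0,\qquad c=\exp\bigl(\tfrac\pi2(s-s^*)\bigr).$$
Then $s^*s=f$, $fs=0$ and $s^*\gamma(s)=0$.

The stable algebra $E=C^*(B,B')$ contains an approximate unit for $C^*(E,s)$. So $C^*(E,s)$ is stable and $c\in\cC$. For $y\in C$ we have $(s-s^*)y=sy$ and $(s-s^*)sy=-y$, and hence $cy=sy$. Thus $cCc^*=sCs^*$, which is orthogonal to its image under $\gamma$. In other words $C\gamma'(C)=0$. Therefore $\gamma'(a^*)$ commutes with $b$, and $(a\gamma'(a^*),b)=(a,b)$.
\end{proof}

\section{Thin automorphisms}

We call $\beta\in\Aut(A)$ {\em thin} if $\beta=\lim\Ad u_n$ for a sequence of unitaries such that $u^*u^r\in H$ for every reindexing $r$. Let $\TI(A)$ be the set of thin automorphisms. The invariance of $H$ and the identities
$$(uv)^*(uv)^r=v^*(u^*u^r)v\cdot v^*v^r,\qquad u(u^r)^*=u(u^*u^r)^{-1}u^*$$
show that $\TI(A)$ is a normal subgroup of $\Aut(A)$. It contains $\Inn(A)$. Since $(u_n^*u_{n+1})\in U_0(F)$, for large $n$ we can join $1$ to $u_n^*u_{n+1}$ by paths which are uniformly asymptotically central. Hence $\TI(A)\subset\AI(A)$.

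\begin{theo}\label{general}
\begin{enumerate}
\item Suppose that $A$ is exact. Then $\TI(A)\neq\Inn(A)$. If $\gamma$ is any outer automorphism, then every thin automorphism is, modulo $\Inn(A)$, a finite product of conjugates of $\gamma^{\pm1}$ by thin automorphisms.
\item Suppose that $A$ has a tracial state and is not exact. Then the intersection of the non-trivial normal subgroups of $\Out(A)$ is trivial.
\end{enumerate}
\end{theo}

The proof needs three lemmas. Fix a gauge $\mu$ for $\cC$. Fix also a gauge $\mu_L$ for the set $\cC^L$ of products of $L$ elements of $\cC$, which is again local.

\begin{lem}\label{unif}
If $(u_n)$ is as in the definition of a thin automorphism, there is $L$ such that $\mu_L(u_m^*u_n)\to0$ and $\mu_L(u_mu_n^*)\to0$ as $m,n\to\infty$.
\end{lem}
\begin{proof}
Suppose that for every $L$ there are $\eps_L>0$ and pairs of arbitrarily large $m,n$ with $\mu_L(u_m^*u_n)\geq\eps_L$. Arrange such pairs in a sequence $(r(k),r'(k))$ tending to infinity, in which each $L$ is served infinitely often. Then $(u^r)^*u^{r'}$ belongs to $H$ but to no $\cC^L$, which is impossible. The same argument applies to $(u_n^*)$.
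\end{proof}

A sequence of finite sets $X_j\subset U(A)$ is {\em sparse} if
$$\|[v,y]\|<4^{-j}\quad\mbox{for }v\in X_j,\ y\in\{a_1,\dots,a_j\}\cup X_1\cup\dots\cup X_{j-1}.$$
Let $G$ be the group of sequences $v=(v_j)$ in which $v_j$ is a group word in $X_j$, of length bounded independently of $j$. We will use the following elementary fact about sequences of unitaries:
\begin{equation}\label{cauchy}
\sum_j\|x_{j-1}^*x_j-y_{j-1}^*y_j\|<\infty\quad\Longrightarrow\quad(x_jy_j^*)\mbox{ converges}.
\end{equation}

\begin{lem}\label{sparse}
For $v\in G$ the limit $\Pi(v)=\lim_j\Ad(v_1\cdots v_j)$ exists in $\Aut(A)$, and $\Pi$ induces a homomorphism $G\to\Out(A)$. If $\|[v_j,y_j]\|\not\to0$ for some $y\in G$, then $\Pi(v)$ is outer.
\end{lem}
\begin{proof}
Put $P_j=v_1\cdots v_j$. For $y\in G$ we have $\|[y_j,P_{j-1}]\|=O(j4^{-j})$. Hence $\Ad P_j(a_i)$ and $\Ad P_j^*(a_i)$ are both Cauchy sequences, and the limit is an automorphism. If $P_j'=v_1'\cdots v_j'$, then $\|P_jP_j'-P_{j-1}P_{j-1}'v_jv_j'\|$ is summable. So $\Pi(v)\Pi(v')$ equals $\Pi(vv')$ modulo $\Inn(A)$, by (\ref{cauchy}). Finally $\Pi(v)(y_j)-v_jy_jv_j^*\to0$, whereas inner automorphisms act trivially on $F$.
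\end{proof}

We also note that
\begin{equation}\label{thinprod}
\Pi(v)\mbox{ is thin if each }\mu(v_j)\mbox{ is small enough in terms of }v_1,\dots,v_{j-1}.
\end{equation}
To be precise, put $\eps_1=1$ and require $\mu(v_j)<\delta(\eps_j)$. Then let $\eps_{j+1}$ be smaller than both $\eps_j/2$ and the number $\eta$ which Lemma~\ref{class}(3) provides for $v_j$ and $\eps_j$. Descending induction on $m$ gives $\mu(v_m\cdots v_n)<\eps_m$ for all $m\leq n$. Therefore $P^*P^r\in\cC\,\cC^{-1}$ for every reindexing $r$.

\begin{lem}\label{frag}
Let $\beta=\lim\Ad u_n\in\Aut(A)$, and let $\Omega$ be a group word in $l$ variables. For $m<n$ let $v(m,n)$ and $v'(m,n)$ be $l$-tuples of unitaries. Suppose that as $m\to\infty$, uniformly in $n$, their entries are asymptotically central and
\begin{equation}\label{approx}
\|u_m^*u_n-\Omega(v(m,n))\|\to0,\qquad\|u_mu_n^*-\Omega(v'(m,n))\|\to0.
\end{equation}
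If $n_0<n_1<\cdots$ increase rapidly enough, then the two sequences
$$v_j=v(n_{2j-1},n_{2j}),\qquad v_j'=v'(n_{2j-2},n_{2j-1})$$
are sparse, and $\beta=\Omega(\Pi(v'))^{-1}\Omega(\Pi(v))$ in $\Out(A)$. Here $\Pi$ is applied to each entry.
\end{lem}
\begin{proof}
The index $n_{2j-1}$ is chosen when $v_1,\dots,v_{j-1}$ are already known, and the index $n_{2j-2}$ when $v'_1,\dots,v'_{j-1}$ are known. So we can make each of the two sequences sparse, and make the errors in (\ref{approx}) summable. Put
$$w_j=u_{n_{2j-1}}^*u_{n_{2j}},\qquad w_j'=u_{n_{2j-2}}u_{n_{2j-1}}^*.$$
Then $u_{n_{2j}}=(w_1'\cdots w_j')^*u_{n_0}(w_1\cdots w_j)$. Let $P_j=\Omega(v_1)\cdots\Omega(v_j)$, and define $P_j'$ similarly. By (\ref{cauchy}), $w_1\cdots w_j=c_jP_j$ and $w_1'\cdots w_j'=c_j'P_j'$, where $(c_j)$ and $(c_j')$ converge. Thus
$$u_{n_{2j}}=P_j'^*\,(c_j'^*u_{n_0}c_j)\,P_j,$$
and the conclusion follows from Lemma~\ref{sparse}.
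\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}(1)]
A non-zero stable algebra is not commutative. So Proposition~\ref{word} gives non-commuting $v,y\in\cC$. Pass to a rapidly increasing subsequence on which $\|[v_n,y_n]\|$ is bounded below. By Lemma~\ref{sparse} and (\ref{thinprod}), $\Pi(v)$ is outer and thin.

Now let $\beta=\lim\Ad u_n$ be thin, with $L$ as in Lemma~\ref{unif}. Consider the word
$$\Omega=\prod_{i=1}^L\bigl(a^{(i)}(c^{(i)})^{-1}\bar c^{(i)}(\bar a^{(i)})^{-1}(\bar c^{(i)})^{-1}c^{(i)},\ b^{(i)}\bigr),$$
which we evaluate only at tuples with $\bar a^{(i)}=\gamma(a^{(i)})$ and $\bar c^{(i)}=\gamma(c^{(i)})$. For $w\in U(A)$ let $\nu(w)$ be the infimum, over all such tuples of unitaries, of
$$\|w-\Omega\|+\sum_i\bigl(\mu(a^{(i)})+\mu(b^{(i)})+\mu(c^{(i)})\bigr).$$
By Proposition~\ref{word}, $\mu_L(w_n)\to0$ implies $\nu(w_n)\to0$. Hence $\nu(u_m^*u_n)$ and $\nu(u_mu_n^*)$ tend to zero. Nearly minimizing tuples then satisfy the hypotheses of Lemma~\ref{frag}.

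When choosing the $n_j$ we can also ensure, by (\ref{thinprod}), that the products $\Pi(a)$, $\Pi(b)$, $\Pi(c)$ of all unbarred entries are thin. Since $\Pi(\gamma(a))=\gamma\Pi(a)\gamma^{-1}$, each factor of $\Omega$ becomes
$$\bigl((\Pi(a),\ \Pi(c)^{-1}\gamma\Pi(c)),\ \Pi(b)\bigr).$$
This is a product of four conjugates of $\gamma^{\pm1}$ by thin automorphisms. So $\beta$ is a product of $8L$ such conjugates in $\Out(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}(2)]
Let $\beta$ be outer. Take $e$ from Lemma~\ref{exist} with $e\beta(e)=0$, and put $x=\beta(e)-e$. Then $x=x^*$ and $\|x_n\|\to1$. We shall find an $\Aut(A)$-invariant closed ideal $K$ of $F$ with $x\notin K$, and an outer $\gamma$ which acts trivially on $F/K$. The kernel of $\Out(A)\to\Aut(F/K)$ is then a non-trivial normal subgroup which does not contain $\beta$.

Since $A$ is not exact, it is not exact as an operator space \cite[Chapter 17]{Pi}. So there are a finite-dimensional subspace $E\ni1$ of $A$ and $\lambda<1$ with the following property: for each u.c.p.\ map $\sigma$ from $A$ to a matrix algebra, some $y\in\bigcup_kM_k(E)$ of norm one has $\|({\rm id}\otimes\sigma)(y)\|<\lambda$. By compactness, a finite set $Y_D$ of such $y$ suffices for all matrix sizes up to $D$.

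Fix $\lambda'\in(\lambda,1)$ and a tracial state $\tau$, and regard $A$ as a subalgebra of $\pi_\tau(A)''$. By (\ref{iso}) and the strong lower semicontinuity of the norm, for each $D$ there are $n=n_D\geq D$ and $\delta_D>0$ such that
\begin{equation}\label{bulk}
\|qx_nyx_nq\|>\lambda'
\end{equation}
for all $y\in Y_D$ and all projections $q\in\pi_\tau(A)''$ with $\tau(1-q)<\delta_D$.

By Lemma~\ref{exist} there are non-commuting $w,w'\in U_0(I)$. By the $\eps$-test there is a positive contraction $f\in I$ with $f(w-1)=w-1$. We choose a subsequence term by term, and relabel it $(w_j,w_j',f_j)$. We require that $\{w_j,w_j'\}$ be sparse and that $\|[w_j,w_j']\|$ be bounded below. With $g_j=(1-f_j)^{1/2}$ we also require
\begin{gather*}
\|g_jw_j-g_j\|<2^{-j},\qquad\|[w_j,g_i]\|<4^{-j}\quad(i<j),\\
\|a_i-g_ja_ig_j-\varphi_j(a_i)\|<2^{-j}\quad(i\leq j),
\end{gather*}
where $\varphi_j$ is factorable through some $M_{d_j}$. Put $D_J=J(d_1+\dots+d_J)$. By (\ref{compress}) and (T1) we may further require that, for every tracial state, the support of $\varphi_j(1)$ has trace less than $2^{-j}\delta_{D_J}/J$ for all $J<j$. The automorphism $\gamma=\Pi(w)$ is outer.

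Let $\mathcal S_L$ be the set of maps $A\to A_\infty$ induced by bounded sequences $(\Phi_n)$ of the following kind. Each $\Phi_n$ is a finite sum of maps
$$a\mapsto c^*\,\theta\varphi_j\theta^{-1}(a)\,c,\qquad c\in A,\ \theta\in\Aut(A),$$
in which every index $j$ occurs at most $L$ times. Consider the $p\in F_+$ for which $a\mapsto ap$ lies in the point-norm closure of $\bigcup_L\mathcal S_L$. As in Lemma~\ref{ideal}, they form the positive part of a closed ideal $K$, which is $\Aut(A)$-invariant.

We check that $\gamma$ is trivial on $F/K$. For $m\leq m'$ put $W=w_m\cdots w_{m'}$, $G_j=g_j\cdots g_m$ and $G_{m-1}=1$. Telescoping gives, for $i\leq m$,
$$\Bigl\|a_i-G_{m'}^*a_iG_{m'}-\sum_{j=m}^{m'}G_{j-1}^*\varphi_j(a_i)G_{j-1}\Bigr\|<2^{1-m},$$
and also $\|G_{m'}(W-1)\|\leq\sum_{j\geq m}(2^{-j}+j4^{-j})$. So any sequence $W$ of such products with $m\to\infty$ satisfies $W-1\in K$. Given $z\in F$, we have $\gamma(z)=WzW^*$ if $m'(n)$ tends to infinity rapidly and $m(n)$ slowly. Hence $\gamma(z)-z\in K$.

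Suppose that $x\in K$, and choose $\eps>0$ with $\eps+(1+\eps)\lambda<\lambda'$. As $E$ is finite-dimensional, there are $L$ and $(\Phi_n)$ in $\mathcal S_L$ such that, for large $n$, we have $\|\Phi_n(1)\|\leq1+\eps$ and $\Phi_n$ is within $\eps$ of $a\mapsto x_nax_n$ in the completely bounded norm on $E$. Take $J\geq L$ large, $D=D_J$ and $n=n_D$. Write $\Phi_n=\Phi'+\Phi''$, where $\Phi'$ collects the terms with $j\leq J$. The map $\Phi'$ factors through a u.c.p.\ map into matrices of size at most $D$. So $\|({\rm id}\otimes\Phi')(y)\|\leq(1+\eps)\lambda$ for some $y\in Y_D$. The support $1-q$ of $\Phi''(1)$ has $\tau(1-q)<\delta_D$, and $q\Phi''(\cdot)q=0$. Thus $\|qx_nyx_nq\|\leq\eps+(1+\eps)\lambda$, contrary to (\ref{bulk}).
\end{proof}

\section{Asymptotically inner automorphisms}

If the tracial state space $T(A)$ is not empty, put $\|a\|_2=\sup_{\tau\in T(A)}\tau(a^*a)^{1/2}$. Let $J\subset A_\infty$ be the ideal of sequences with $\|x_n\|_2\to0$, and let $q:A_\infty\to A^\infty=A_\infty/J$ be the quotient map. The {\em uniform tracial completion} $M\subset A^\infty$ consists of the classes of bounded $\|\cdot\|_2$-Cauchy sequences. These are exactly the elements fixed by all reindexings. Traces and automorphisms of $A$ extend to $M$ by continuity.

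\begin{theo}\label{ident}
\begin{enumerate}
\item If $A$ is a Kirchberg algebra, then $\TI(A)=\AI(A)$.
\item If $A$ is finite classifiable, then an automorphism is thin if and only if it is asymptotically inner and its extension to $M$ is inner.
\end{enumerate}
\end{theo}

Suppose that $\beta=\lim_{t\to\infty}\Ad u_t$, and write $u=(u_n)$. For a reindexing $r$, the terms of $w=u^*u^r$ are joined to $1$ by uniformly asymptotically central paths. The difficulty is that the lengths of these paths need not be bounded.

\begin{proof}[Proof of (1)]
Here $I=F$, by pure infiniteness and nuclearity. Let $w$ be as above. Since $A$ absorbs the strongly self-absorbing algebra $\cO_\infty$, there are unital homomorphisms $\rho_n:A\otimes\cO_\infty\to A$ with $\|\rho_n(a\otimes1)-a\|<1/n$ for $a\in\{a_1,\dots,a_n,w_n\}$. A projection $p\neq0,1$ in $\cO_\infty$ is a minimal projection of a copy of $\cK$ in $\cO_\infty$. Apply the construction of Lemma~\ref{class}(1) to the $n$-th path. It approximates $w_n\otimes p+1\otimes(1-p)$, within $1/n$, by a commutator $(d_n,1\otimes e^{ik_n})$. Here $\|k_n\|\leq\pi$, and $d_n$ is diagonal with entries on the path. Both sequences asymptotically commute with $A\otimes1$, so the image of the commutator under $(\rho_n)$ lies in $U_0(F)$. The same holds with $1-p$ in place of $p$. Therefore $w\in U_0(F)$.

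Now $w\in U_0(C)$ for a separable $C\subset F$, and there is a unital copy of $\cO_\infty$ in $F\cap C'$. With $p$ in this copy, both factors in $w=(wp+1-p)(p+w(1-p))$ lie in $U_0$ of a copy of $C\otimes\cK$. So $w\in\cC^2$.
\end{proof}

For the rest of this section $A$ is finite classifiable. We recall that the total invariant $\uK T_u(C)$ of \cite{CGSTW} consists of $\Aff T(C)$, the total K-theory $\uK(C)$, and the quotient $\Ka(C)$ of $U_\infty(C)$ by its closed commutator subgroup. The Thomsen map $\Th:\Aff T(C)\to\Ka(C)$ sends $\hat h$ to $[e^{2\pi ih}]$. Its kernel is the closure of the image of $K_0(C)$, and its range is the kernel of $\Ka(C)\to K_1(C)$. Morphisms preserve the units and the Bockstein operations, and commute with these maps. They must also commute with natural maps $\zeta^{(m)}:K_0(C;\Z/m)\to\Ka(C)$, which lift the Bockstein maps into $K_1(C)$. We use the following known results.
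\begin{itemize}
\item[(a)] $A$ has stable rank one and strict comparison \cite{Ror}. The limit traces have dense convex hull in $T(A_\infty)$; see \cite{Oz} and \cite[\S4]{CGSTW}.
\item[(b)] For each positive contraction $f\in F\cap J$ there is $s\in F$ with $s^*s=f$ and $fs=0$. This is property (SI) for the pair $f$, $1-f$ \cite[Theorem 4.2]{MS}.
\item[(c)] For separable $D=D^*\subset A_\infty$, the map $q$ takes $A_\infty\cap D'$ onto $A^\infty\cap q(D)'$ \cite[\S4]{KR}. The latter algebra contains unital copies of all matrix algebras \cite{CETWW}, and each of its unitaries is $e^{ih}$ for a self-adjoint $h$ in it with $\|h\|\leq\pi$ \cite[Proposition 2.1]{CETW}.
\item[(d)] Unital homomorphisms $A\to A^\infty$ which agree on traces are unitarily equivalent \cite[Theorem A]{CETW}.
\item[(e)] Let $C$ be unital, separable, nuclear and satisfy the UCT. The approximate unitary equivalence classes of unital embeddings $C\to A$ correspond bijectively to the morphisms $\uK T_u(C)\to\uK T_u(A)$ which take traces to faithful traces. Every morphism of Elliott invariants with this property is realized by an embedding \cite[Theorem B, Corollary C]{CGSTW}.
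\item[(f)] For $C$ as in (e), full unital homomorphisms $C\to A_\infty$ which agree on $\uK T_u$ are unitarily equivalent \cite[Theorem 1.1 and \S9]{CGSTW}.
\end{itemize}

\begin{lem}\label{tr}
We have $I=F\cap J$ and $H=\cC=U_0(I)$. Every unitary of $A^\infty\cap A'$ is the image of a commutator $(e^{ih},e^{ih'})$, where $h,h'\in F$ are self-adjoint of norm at most $\pi$.
\end{lem}
\begin{proof}
Condition (T2) holds by nuclearity. By strict comparison, (T1) is equivalent to membership in $J$. Applying (b) countably many times, we can enlarge any separable subalgebra of $I$ to a separable stable one. This proves the first sentence.

Let $y\in A^\infty\cap A'$ be unitary. By (c), take a unital copy of $M_N$ commuting with $A$ and $y$. The commutator of ${\rm diag}(1,y,\dots,y^{N-1})$ with the cyclic shift agrees with $y$ except in one diagonal entry. So it is within $2N^{-1/2}$ of $y$ in $\|\cdot\|_2$. By (c), both unitaries lift to exponentials of the required kind. Now apply the $\eps$-test.
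\end{proof}

Let $z_0\in C(\T)$ be the identity function and put $SA=A\otimes C_0(\T\setminus\{1\})$. For a projection $p\in M_k(A)$ put $b_p=p\otimes z_0+1-p$. We have $\uK(A\otimes C(\T))=\uK(A)\oplus\uK(SA)$, and $[p]\mapsto[b_p]$ identifies $K_0(A)$ with $K_1(SA)$.

A unitary $w\in F$ defines a homomorphism $\Phi_w:A\otimes C(\T)\to A_\infty$ by $a\otimes f\mapsto af(w)$. Put $\kappa(w)=\uK(\Phi_w|_{SA})$. This is additive in $w$, because $ww'\oplus1$ and $w\oplus w'$ are homotopic in $U(M_2(F))$. Denote by $\nu$ each of the natural maps
$$K_i(A_\infty;\Z/m)\longrightarrow\prod_nK_i(A;\Z/m)\Big/\bigoplus_nK_i(A;\Z/m),$$
where $m=0$ gives ordinary K-theory. Lift $pw+1-p$ to a sequence of unitaries, and let $\Delta_p(w)$ be the sequence of their classes in $\Ka(A)$. We take it modulo the sequences which are eventually of the form $\Th(f_n)$ with $\|f_n\|\to0$. Then $\nu\kappa$ and the $\Delta_p$ are homomorphisms from $U(F)$ to abelian groups, and they are compatible with reindexing. Call $w$ {\em null} if all of them vanish on $w$.

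\begin{lem}\label{null}
If $w$ is null and $w-1\in I$, then $w\in U_0(I)$.
\end{lem}
\begin{proof}
{\em Step 1. A sequence of unitaries in $M_k(A)$, each trivial in $\Ka(A)$, is trivial in $\Ka(A_\infty)$.}

We first show that each such unitary $v$ is a limit of unitaries $e^{2\pi ih}$ with $\|h\|\leq1$ and $\Th(\hat h)=0$; compare \cite{Li2}. This is clear if the spectrum of $v$ is not $\T$. Otherwise define a unital positive map $\Lambda:C[-1,1]\to C(\T)$ by
$$\Lambda f(e^{2\pi it})=(1-t)f(t)+tf(t-1),\qquad0\leq t\leq1.$$
By (e) for $M_k(A)$, there is a self-adjoint $h$ with spectrum $[-1,1]$ and $\tau(f(h))=\tau(\Lambda f(v))$ for all $\tau$ and $f$. Then $\hat h=0$, and $e^{2\pi ih}$ has the same spectral measures as $v$. So the two unitaries define embeddings of $C(\T)$ with the same total invariant. By (e) they are approximately unitarily equivalent.

The given sequence therefore equals $e^{2\pi ih}$ for some $h\in M_k(A_\infty)$, where $\hat h_n$ is within $1/n$ of the image of some $\xi_n\in K_0(A)$. By (a), $\nu$ identifies $K_0(A_\infty)$ with the group of sequences which are bounded in trace. So $(\xi_n)$ defines an element of $K_0(A_\infty)$. Its image is $\hat h$ on limit traces, and hence on all traces. This proves Step 1.

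{\em Step 2. $\kappa(w)=0$, and each $pw+1-p$ is trivial in $\Ka(A_\infty)$.}

The second assertion follows from $\Delta_p(w)=0$ and Step 1. It implies that $\kappa(w)$ vanishes on $K_1(SA)$. It also vanishes on $K_0(SA)$, because $\nu$ is injective on $K_0(A_\infty)$.

On $K_0$ the injection $\nu$ has torsion-free cokernel. On $K_1$ the map $\nu$ is surjective, by stable rank one. By Step 1 its kernel consists of classes of sequences $(e^{ih_n})$, with $(h_n)$ possibly unbounded, and so the kernel is divisible. In both degrees, therefore, $\nu$ becomes injective after tensoring with $\Z/m$. Let $\xi\in K_i(SA;\Z/m)$. The Bockstein image of $\kappa(w)\xi$ is zero, so $\kappa(w)\xi$ lies in the subgroup $K_i(A_\infty)\otimes\Z/m$. There $\nu$ is injective, and hence $\kappa(w)\xi=0$.

{\em Step 3.} Take a self-adjoint $h$ with spectrum $[-\pi,\pi]$ in a unital copy of $\cZ$ in $F$, and put $z=e^{ih}$. The map $\Phi_z$ is full, since it extends to the simple algebra $A\otimes\cZ$. The map $\Phi_{wz}$ agrees with $\Phi_z$ modulo $J$. So it is also full, by strict comparison, and the two maps agree on traces by (a). By Step 2 they agree on $\uK$ and on the classes of the $b_p$. These classes generate $\Ka(A\otimes C(\T))$ together with the ranges of $\Ka(A)$ and $\Th$. Thus (f) gives a unitary $v\in F$ with $wz=vzv^*$.

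Now $q(v)$ commutes with $A$ and $q(z)$. By (c) it lifts to a unitary $v_1$ commuting with $A$ and $z$. Replacing $v$ by $vv_1^*$, we may assume that $v-1\in I$. Then $t\mapsto(v,e^{ith})$ is a path of unitaries in $1+I$ from $1$ to $w$.
\end{proof}

\begin{lem}\label{det}
Let $d:K_0(A)\to\Aff T(A)$ be a homomorphism. There are unital homomorphisms $\Psi:A\otimes C(\T)\to A$, with $\Psi|_A$ arbitrarily close to the identity on any finite set, such that $\uK(\Psi|_{SA})=0$ and $[\Psi(b_p)]=\Th(d[p])$ in $\Ka(A)$ for all $p$.
\end{lem}
\begin{proof}
Take an isomorphism $\iota:A\otimes\cZ\to A$ such that $\iota(\cdot\otimes1)$ is approximately unitarily equivalent to the identity. Take $h\in\cZ$ with spectrum $[-\pi,\pi]$ and trace zero. The embedding $\Psi_0(a\otimes f)=\iota(a\otimes f(e^{ih}))$ vanishes on $\uK(SA)$ and on the classes of the $b_p$. Add to $\Ka(\Psi_0)$ the composite
$$\Ka(A\otimes C(\T))\to K_1(A\otimes C(\T))\to K_0(A)\stackrel{d}{\to}\Aff T(A)\stackrel{\Th}{\to}\Ka(A),$$
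and leave the other parts of $\uK T_u(\Psi_0)$ unchanged. The composite vanishes on the range of $\Th$, and its values are trivial in $K_1(A)$. It also vanishes on the ranges of the $\zeta^{(m)}$, since $d$ kills torsion. So we again have a morphism of total invariants, and (e) realizes it by an embedding $\Psi$. The restriction $\Psi|_A$ has the same invariant as the identity. By (e), suitable unitary conjugates of $\Psi$ are as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ident}(2)]
If $(u_n)$ exhibits $\beta$ as thin, then $q(u)$ is fixed by all reindexings. So it is a unitary of $M$, and it implements $\beta$.

Conversely, let $\beta=\lim_{t\to\infty}\Ad u_t$, and suppose that $\beta=\Ad y$ with $y\in U(M)$. For a projection $p\in M_k(A)$ choose $v$ with $v^*v=p$ and $vv^*=\beta(p)$. For $t\geq T$, with $T$ large, let $x_p(t)$ be the unitary part of the almost unitary element $v^*u_tp+1-p$. Let $\delta_p(n)\in\Aff T(A)$ be the de la Harpe--Skandalis determinant of the path $x_p|_{[T,n]}$; for a smooth path this is
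$$\delta_p(n)(\tau)=\frac1{2\pi i}\int_T^n\tau\bigl(\dot x_p(t)x_p(t)^*\bigr)\,dt.$$
Changing $v$ or $T$ changes $\delta_p$ by a constant. If $p=s^*s$ and $p'=ss^*$, take $v'=\beta(s)vs^*$. Then $v'^*u_tp'-s(v^*u_tp)s^*\to0$, so $\delta_p-\delta_{p'}$ converges. The construction is additive under direct sums. It therefore defines a homomorphism from $K_0(A)$ to the space of sequences in $\Aff T(A)$ modulo convergent sequences.

Choosing a linear section of this quotient of vector spaces, we get homomorphisms $d_n:K_0(A)\to\Aff T(A)$ such that $d_n[p]-\delta_p(n)$ converges for every $p$. Since $x_p(m)^*x_p(n)-(pu_m^*u_n+1-p)\to0$ as $m,n\to\infty$, we have
$$\Delta_p(u^*u^r)=\bigl(\Th(d_{r(n)}[p]-d_n[p])\bigr)_n$$
for every reindexing $r$. Also $\nu\kappa(u^*u^r)=0$. Indeed, the paths from $1$ to $u_n^*u_{r(n)}$ define a homomorphism $SA\to C([0,1],A)_\infty$ whose endpoint evaluations are $0$ and $\Phi_{u^*u^r}|_{SA}$.

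Apply Lemma~\ref{det} to $-d_n$, obtaining $\Psi_n$ with $\Psi_n|_A\to{\rm id}$. Put $z=(\Psi_n(1\otimes z_0))\in U(F)$. Then $\Phi_z$ is induced by $(\Psi_n)$, so $\nu\kappa(z)=0$ and $\Delta_p(z)=(-\Th(d_n[p]))_n$. It follows that $z^*(u^*u^r)z^r$ is null for every $r$.

Finally $q(uz)^*y$ is a unitary of $A^\infty\cap A'$. By Lemma~\ref{tr} it lifts to a commutator $c\in U(F)$, which is null. Put $\tilde u=uzc$. Then $\Ad\tilde u_n\to\beta$ and $q(\tilde u)=y$. For every $r$ the unitary $\tilde u^*\tilde u^r$ is null and belongs to $1+I$. By Lemmas~\ref{null} and \ref{tr} it belongs to $H$. So $\beta$ is thin.
\end{proof}

\section{Main Theorem}

Recall that $\Out_T(M)$ is the group of automorphisms of $M$ which fix the extension of every $\tau\in T(A)$, modulo $\Inn(M)$.

\begin{prop}\label{onto}
Let $A$ be finite classifiable. Every element of $\Out_T(M)$ is the image of a product of two commutators of elements of $\AI(A)$.
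\end{prop}
\begin{proof}
Let $\alpha$ represent the given element. It is isometric for $\|\cdot\|_2$. A limit trace restricts on $M$ to the extension of a trace of $A$. So by (a), $\alpha|_A$ and the inclusion $A\to A^\infty$ agree on traces. By (c) and (d) there are $u_n\in U(A)$ such that $\Ad u_n\to\alpha$ pointwise in $\|\cdot\|_2$, first on $A$ and hence on $M$. Then also $\Ad u_n^*\to\alpha^{-1}$. So $u_m^*u_n$ and $u_mu_n^*$ are asymptotically central in $\|\cdot\|_2$ as $m,n\to\infty$.

Apply Lemma~\ref{tr}, and take nearly minimizing solutions as in the proof of Theorem~\ref{general}(1). We obtain pairs $v(m,n)$ and $v'(m,n)$ of exponentials $e^{ih}$, where $\|h\|\leq\pi$ and the elements $h$ are asymptotically central {\em in norm}. They satisfy (\ref{approx}) in $\|\cdot\|_2$, with $\Omega$ the commutator word.

The proof of Lemma~\ref{frag} now applies. The only change is that $(c_j)$ and $(c'_j)$ converge in $\|\cdot\|_2$, to unitaries of $M$. Thus $\alpha=\Omega(\Pi(v'))^{-1}\Omega(\Pi(v))$ modulo $\Inn(M)$. Each of the four infinite products is asymptotically inner, along the path made up of the segments $t\mapsto e^{ih_1}\cdots e^{ih_{j-1}}e^{ith_j}$.
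\end{proof}

Put $\Gamma(A)=\Aut(A)/\AI(A)$. This group acts on the set $X$ of extremal tracial states.

\begin{theo}\label{main}
Let $A$ be an infinite-dimensional unital separable simple $C^*$-algebra.
\begin{enumerate}
\item If $A$ is exact, then $\TI(A)/\Inn(A)$ is a non-abelian simple group, and it is contained in every non-trivial normal subgroup of $\Out(A)$. If $A$ has a tracial state, then $\Out(A)$ has a least non-trivial normal subgroup if and only if $A$ is exact.
\item If $A$ is a Kirchberg algebra, then $\AI(A)/\Inn(A)$ is simple. The non-trivial normal subgroups of $\Out(A)$ are the preimages of the normal subgroups of $\Gamma(A)$.
\item If $A$ is finite classifiable, then the sequence
$$1\longrightarrow\TI(A)/\Inn(A)\longrightarrow\AI(A)/\Inn(A)\longrightarrow\Out_T(M)\longrightarrow1$$
is exact, and $\AI(A)/\Inn(A)$ is perfect.
\item If $A$ is finite classifiable and $X$ is finite, then
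$$\Aut(A)/\TI(A)\cong\Out(\cR)^X\rtimes\Gamma(A),$$
where $\Gamma(A)$ permutes the factors. The non-trivial normal subgroups of $\Out(A)$ are the preimages of the groups $\Out(\cR)^Y\rtimes N$. Here $Y\subset X$ is $\Gamma(A)$-invariant, and $N$ is a normal subgroup of $\Gamma(A)$ which fixes $X\setminus Y$ pointwise.
\end{enumerate}
\end{theo}
\begin{proof}
Assertion (1) follows from Theorem~\ref{general}. The group is not abelian, since that proof, with $\gamma$ thin, writes each of its elements as a product of commutators. Assertion (2) then follows from Theorem~\ref{ident}(1).

The sequence in (3) is exact by Theorem~\ref{ident}(2) and Proposition~\ref{onto}. Its first and last terms are perfect, by (1) and Proposition~\ref{onto}. Hence so is the middle term.

For (4) write $\Sigma=\Out(\cR)$. By \cite{Co2}, $M=\bigoplus_{\tau\in X}\pi_\tau(A)''\cong\cR^X$. Thus $\Out(M)=\Sigma^X\rtimes{\rm Sym}(X)$ and $\Out_T(M)=\Sigma^X$. The map $\Aut(A)\to\Out(M)\times\Gamma(A)$ has kernel $\TI(A)$. Its range lies in the fibre product over ${\rm Sym}(X)$, maps onto $\Gamma(A)$, and contains $\Sigma^X\times\{1\}$ by (3). So the range is the whole fibre product, which is $\Sigma^X\rtimes\Gamma(A)$.

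By (1) it remains to find the normal subgroups $L$ of this group. Since $\Sigma$ is non-abelian and simple \cite{Co1}, $L\cap\Sigma^X=\Sigma^Y$ for an invariant set $Y$. Then $L/\Sigma^Y$ centralizes $\Sigma^{X\setminus Y}$ in $\Sigma^{X\setminus Y}\rtimes\Gamma(A)$. That centralizer consists of the elements $(1,g)$ for which $g$ fixes $X\setminus Y$ pointwise. So $L$ has the stated form. Conversely, all subgroups of that form are normal.
\end{proof}

Combining (3) with \cite[Theorem 4.4]{KK} gives a purely algebraic description of asymptotic innerness.

\begin{cor}
If $A$ is an AT algebra of real rank zero, then $\AI(A)/\Inn(A)$ is the commutator subgroup of $\Ap(A)/\Inn(A)$. Every homomorphism from $\Ap(A)/\Inn(A)$ to an abelian group factors through the Kishimoto--Kumjian invariant $\tilde\eta$.
\end{cor}

\begin{ex}
We have $\Gamma(\cO_n)=1$ for $2\leq n\leq\infty$, by \cite{Ph2}. So $\Out(\cO_n)$ is simple.

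Now let $A$ be a UHF algebra or $\cZ$. Again $\Gamma(A)=1$, by \cite{KK} and \cite{DW}. The group $U(A)$ is connected, and the kernel of the determinant is its commutator subgroup \cite{NRo}. As the trace is unique, this subgroup and the scalars generate $U(A)$. The commutator subgroup is simple modulo its centre \cite{CR}, and so $\Inn(A)$ is simple. Since $\Inn(A)$ has trivial centralizer, it lies in every non-trivial normal subgroup of $\Aut(A)$. The normal subgroups of $\Aut(A)$ are therefore exactly
$$1\subset\Inn(A)\subset\TI(A)\subset\Aut(A).$$
Here $\TI(A)$ consists of the automorphisms which are weakly inner in the tracial representation, and the top quotient is $\Out(\cR)$.
\end{ex}

\begin{ex}
Let $A_\theta$ be an irrational rotation algebra. By \cite{ER} and \cite[Example 4.5]{KK} there is an exact sequence
$$0\longrightarrow\bigl(\mathbf R/(\Z+\theta\Z)\bigr)^2\longrightarrow\Gamma(A_\theta)\longrightarrow GL_2(\Z)\longrightarrow1.$$
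Theorem~\ref{main} gives $\Aut(A_\theta)/\TI(A_\theta)\cong\Out(\cR)\times\Gamma(A_\theta)$. Thus the kernel $\AI(A_\theta)/\Inn(A_\theta)$ of the Kishimoto--Kumjian invariant has exactly one proper non-trivial normal subgroup. That subgroup is simple, and the quotient is $\Out(\cR)$.
\end{ex}

\end{document}
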